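# A direct bijective proof of the Rogers–Ramanujan identities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garsia and Milne obtained a bijection for the Rogers–Ramanujan identities from their involution principle, and the problem of finding a direct one has remained open. We construct a direct bijection for both identities. It uses no signs and no cancellation, and both directions take $O(n^2)$ arithmetic operations on a partition of $n$. It also gives a refinement which counts the parts divisible by $4$ on the product side.

**Contents.** 1. Introduction. 2. Preliminaries. 3. How does the bijection work? 4. Proof that $\Phi$ and $\Psi$ are inverse bijections.

## 1 Introduction

Throughout, $\mathbb N=\{0,1,2,\dots\}$, the sum of the parts of a partition $\lambda$ is $|\lambda|$, and $\lambda\cup\mu$ is the union of two partitions as multisets. We write $(x;q)_n=\prod_{0\le k<n}(1-xq^k)$ and $(x_1,\dots,x_r;q)_n=\prod_i(x_i;q)_n$, where $n$ may be infinite.

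Fix $a\in\{0,1\}$. Let $\mathcal D_a$ be the set of partitions whose parts exceed $a$ and differ by at least $2$. Let $\mathcal C_a$ be the set of partitions whose parts are congruent to $\pm(1+a)$ modulo $5$.

**Theorem 1.1** (Rogers–Ramanujan [19, 20]). *For every $n$, the sets $\mathcal D_a$ and $\mathcal C_a$ contain equally many partitions of $n$. Equivalently,*
$$\sum_{k\ge0}\frac{q^{k^2+ak}}{(q;q)_k}=\frac1{(q^{1+a},q^{4-a};q^5)_\infty}.$$

Many theorems of this shape are known, and some have been explained by an algorithm which turns one kind of partition into the other. Bressoud [5] found such an algorithm for Schur's theorem. Konan [14] found one for Siladić's identity, which comes from the affine Lie algebra $A_2^{(2)}$, and for its generalization to any number of colors. In these cases the product side counts partitions into distinct colored parts, and the algorithm merges and moves neighboring parts.

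For Theorem 1.1 itself, no direct bijection has been available. The bijections of Garsia and Milne [11] and of Bressoud and Zeilberger [6] rest on the involution principle: one alternates sign-reversing involutions on a much larger set until a fixed point appears. The combinatorial proof of Boulet and Pak [3] also passes through an alternating sum. The problem of a direct bijection is discussed in [3] and in Pak's survey [17].

The closest earlier result is due to Corteel [8]. Using cylindric partitions, as in work of Foda and Welsh [9], and the Robinson–Schensted–Knuth correspondence, she proved the identities bijectively *after multiplying both sides by* $1/(q;q)_\infty$. More recently, Stanton [21, 22] has proposed other routes towards a direct bijection. Guo, Shen, Liu and Zhi [13] obtain a bijection for the first identity by selecting, for each $n$, a nonzero term in the determinant of a change-of-basis matrix.

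Our main result is the following.

**Theorem 1.2.** *For $a\in\{0,1\}$, the algorithms $\Phi:\mathcal D_a\to\mathcal C_a$ and $\Psi:\mathcal C_a\to\mathcal D_a$ of Section 3.2 are mutually inverse bijections, and $|\Phi(\lambda)|=|\lambda|$. On a partition of $n$, each takes $O(n^2)$ arithmetic operations on integers of size $O(n)$.*

The word "direct" has no agreed formal definition, so we say what it means here. The map $\Phi$ is a composition of six explicit weight-preserving bijections between unsigned sets. Nothing is adjoined to the input and cancelled afterwards, and no other partition of $n$ is listed or counted. The proof uses neither Theorem 1.1 nor any $q$-series identity.

For example, $\Phi$ acts as follows for $(a,n)=(0,9)$ and $(a,n)=(1,11)$.

| $\lambda\in\mathcal D_0$ | $\Phi(\lambda)$ | $\lambda\in\mathcal D_1$ | $\Phi(\lambda)$ |
|---|---|---|---|
| $9$ | $9$ | $11$ | $3+2+2+2+2$ |
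| $8+1$ | $6+1+1+1$ | $9+2$ | $7+2+2$ |
| $7+2$ | $4+4+1$ | $8+3$ | $3+3+3+2$ |
| $6+3$ | $1+\cdots+1$ | $7+4$ | $8+3$ |
| $5+3+1$ | $4+1+1+1+1+1$ | | |

The construction also refines the identities. Formula (3.4) defines a statistic $b(\lambda)$ on $\mathcal D_a$, which is read off before the iterative part of $\Phi$ begins.

**Theorem 1.3.** *The number of partitions $\lambda\in\mathcal D_a$ of $n$ with $b(\lambda)=j$ equals the number of partitions of $n$ in $\mathcal C_a$ with exactly $j$ parts divisible by $4$.*

Generating functions give a quick outline of $\Phi$. With $\psi=\sum_{t\in\mathbb Z}q^{4t^2-2t}$, it realizes the chain
$$
\begin{aligned}
\sum_{k\ge0}\frac{q^{k^2+ak}}{(q;q)_k}
&=(-q^2;q^2)_\infty\sum_{\ell\ge0}\frac{q^{\ell^2+2a\ell}}{(q^4;q^4)_\ell}
=\psi\cdot\frac1{(q^4;q^4)_\infty}\sum_{\ell\ge0}\frac{q^{\ell^2+2a\ell}}{(q^4;q^4)_\ell}\\
&\overset{(*)}{=}\psi\cdot\frac1{(q^4;q^4)_\infty}\cdot\frac{\sum_{s\in\mathbb Z}q^{5s^2-(4-2a)s}}{(q^{4+4a},q^{16-4a},q^{20};q^{20})_\infty}\\
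&=(-q^2;q^2)_\infty\,\frac{\sum_{s\in\mathbb Z}q^{5s^2-(4-2a)s}}{(q^{4+4a},q^{16-4a},q^{20};q^{20})_\infty}
=\frac1{(q^{1+a},q^{4-a};q^5)_\infty}.
\end{aligned}
$$
Like Corteel's correspondence, our bijection for $(*)$ needs an unrestricted partition as an extra input, and it returns one. The new point is that this partition is needed only in base $q^4$. In that base it can be taken out of $\lambda$ itself, and put back at the end.

Several ingredients come from earlier work. The first equality is due to Rogers [19], and its combinatorial form to Bressoud [4]. Sylvester's bijection for the triple product, the $2$-quotient and Glaisher's map are classical; see [17]. The local moves used for $(*)$ are the toggles in Pak's description [16] of the Robinson–Schensted–Knuth correspondence. Langer [15] used local rules of this type for Borodin's formula [2] on cylindric partitions, and Godar and Young [12] iterated toggles on plane partitions with nonzero asymptotics. The sequences that we toggle encode restricted partition pairs in the sense of Burge [7]. Their underlying poset appears, with weak inequalities, in [10]. We prove everything that we use.

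Section 2 collects the elementary bijections and introduces the sequences on which the main step acts. Section 3 describes $\Phi$ and $\Psi$ and follows an example. Section 4 completes the proofs of Theorems 1.2 and 1.3.

## 2 Preliminaries

Let $\mathcal P$ be the set of all partitions, padded with zeros when convenient, and let $\mathcal Q$ be the set of partitions into distinct parts. Reducing multiplicities modulo $2$ shows that

$$\text{every partition is uniquely of the form }\rho\cup\rho\cup\varepsilon\text{ with }\rho\in\mathcal P,\ \varepsilon\in\mathcal Q.\tag{2.1}$$

### 2.1 Sylvester's bijection and three consequences

Let $A,B$ be finite subsets of $\mathbb N$. List the set $A\cup\{-1-v:v\in\mathbb N\setminus B\}$ as $y_1>y_2>\cdots$, and put
$$\sigma(A,B)=(s,\rho),\qquad s=\#A-\#B,\qquad \rho_k=y_k+k-s.$$

**Lemma 2.1.** *The map $\sigma$ is a bijection onto $\mathbb Z\times\mathcal P$, and*
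$$\sum_{u\in A}\Big(u+\frac12\Big)+\sum_{v\in B}\Big(v+\frac12\Big)=\frac{s^2}2+|\rho|.\tag{2.2}$$

*Proof.* For large $K$ we have $y_{K+s}=-K$. So the weakly decreasing sequence $\rho$ is eventually zero. Conversely, the set $\{\rho_k-k+s\}$ is bounded above and contains all sufficiently negative integers, so it comes from a unique pair $(A,B)$.

Now sum $y_k+\frac12$ over $k\le K+s$. In terms of $(A,B)$, the result is the left side of (2.2) minus $K^2/2$. In terms of $(s,\rho)$, it is $|\rho|+(s^2-K^2)/2$. ∎

**The map $S_1$.** For $\delta\in\mathcal Q$, put
$$(t,\rho)=\sigma(\{u:4u+1\in\delta\},\{v:4v+3\in\delta\}),\qquad \pi=\rho\cup\rho\cup\{d/2:d\in\delta\text{ even}\}.$$
By (2.1) and Lemma 2.1, $S_1:\delta\mapsto(t,\pi)$ is a bijection $\mathcal Q\to\mathbb Z\times\mathcal P$. The odd parts of $\delta$ sum to $2t^2-t+4|\rho|$, so
$$|\delta|=2t^2-t+2|\pi|.\tag{2.3}$$

**The map $S_2$.** Let $\mathcal Q_a$ be the set of partitions into distinct parts congruent to $\pm(1+2a)$ modulo $10$. For $\omega\in\mathcal Q_a$, put
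$$S_2(\omega)=(s,\rho)=\sigma(\{u:10u+1+2a\in\omega\},\{v:10v+9-2a\in\omega\}).$$
This is a bijection $\mathcal Q_a\to\mathbb Z\times\mathcal P$, and
$$|\omega|=5s^2-(4-2a)s+10|\rho|.\tag{2.4}$$

**The map $S_3$.** A partition $\nu$ is determined by the sets $A$ and $B$ of arm and leg lengths of its diagonal cells. These are arbitrary finite subsets of $\mathbb N$ with $\#A=\#B$. For $e\in\{0,1\}$, let $A_e=\{w:2w+e\in A\}$, and define $B_e$ in the same way. The condition $\#A=\#B$ says exactly that
$$\sigma(A_0,B_1)=(c,\nu^0),\qquad\sigma(A_1,B_0)=(-c,\nu^1)$$
with the same integer $c$. Hence $S_3:\nu\mapsto(c,\nu^0,\nu^1)$ is a bijection $\mathcal P\to\mathbb Z\times\mathcal P^2$.

Let $\operatorname{ev}(\nu)$ and $\operatorname{od}(\nu)$ count the cells $(i,j)$ of $\nu$ with $i+j$ even and odd respectively. A diagonal hook with arm $u$ and leg $v$ has $(\lfloor u/2\rfloor+\frac12)+(\lfloor v/2\rfloor+\frac12)$ even cells. Its number of even cells minus its number of odd cells is $\frac12((-1)^u+(-1)^v)$. Summing over the hooks and using (2.2), we get
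$$\operatorname{ev}(\nu)=c^2+|\nu^0|+|\nu^1|,\qquad\operatorname{ev}(\nu)-\operatorname{od}(\nu)=c.\tag{2.5}$$

### 2.2 The maps of Bressoud and Glaisher

Let $\mathcal W=\bigsqcup_{\ell\ge0}\mathbb N^\ell$. For $g=(g_1,\dots,g_\ell)\in\mathcal W$, set
$$\|g\|=\ell^2+2a\ell+4\sum_{r=1}^{\ell}rg_r.$$

Given $\lambda\in\mathcal D_a$, subtract $1,3,5,\dots$ from its parts, starting with the smallest. The result is an arbitrary finite multiset of integers $\ge a$, in which zeros are kept. Write its even members as $2v_1\ge\dots\ge2v_\ell$ and its odd members as $2u_1+1\le\dots\le2u_j+1$. Put $v_{\ell+1}=a$, and write
$$v_r-v_{r+1}=2g_r+e_r,\qquad g_r\in\mathbb N,\quad e_r\in\{0,1\}\qquad(1\le r\le\ell).$$
Let $\delta$ have as parts the integers $r\le\ell$ with $e_r=1$, together with $\ell+r+u_r$ for $1\le r\le j$. Set $\operatorname{Br}(\lambda)=(g,\delta)$.

**Lemma 2.2.** *The map $\operatorname{Br}:\mathcal D_a\to\mathcal W\times\mathcal Q$ is a bijection, and $|\lambda|=\|g\|+2|\delta|$.*

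*Proof.* The word $g$ gives $\ell$. Together with the parts of $\delta$ that are at most $\ell$, it encodes an arbitrary sequence $v_1\ge\dots\ge v_\ell\ge a$. The larger parts of $\delta$ encode an arbitrary sequence $0\le u_1\le\dots\le u_j$. The weight formula follows from
$$|\lambda|=(\ell+j)^2+2a\ell+2\sum r(2g_r+e_r)+j+2\sum u_r$$
and
$$2|\delta|=2\sum re_r+2\ell j+j^2+j+2\sum u_r.\qquad∎$$

Let $K_a$ be the set of positive integers which are congruent to $\pm(1+a)$ modulo $5$ and not divisible by $4$. Its odd members are those congruent to $\pm(1+2a)$ modulo $10$. Let $\mathcal G_a$ be the set of partitions into distinct parts, each of which is either an odd member of $K_a$ or an even number not divisible by $5$.

If $d$ is odd and prime to $5$, exactly one of $d$ and $2d$ lies in $K_a$. So the parts allowed in $\mathcal G_a$ are the numbers $2^jk$ with $j\ge0$ and $k\in K_a$, and this expression is unique. Let $\operatorname{Gl}$ replace each part $2^jk$ by $2^j$ copies of $k$. Binary expansion of multiplicities gives the following.

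**Lemma 2.3.** *The map $\operatorname{Gl}$ is a size-preserving bijection from $\mathcal G_a$ onto the set of partitions with parts in $K_a$.*

### 2.3 Admissible sequences and tilings

Put
$$I_0=\{1,2,3,\dots\},\qquad I_1=\{-1,1,2,3,\dots\},\qquad J_p=\{i\in I_1:i\ge p\}\quad(p\in I_1).$$
Thus $I_a=J_{1-2a}$. For $\eta\in\{0,1\}$, the *ground sequence* of type $\eta$ is
$$\gamma_i=-\Big\lceil\frac{i+\eta}2\Big\rceil.$$
An integer sequence $z=(z_i)_{i\in J_p}$ is *admissible of type $\eta$* if
$$z_i>z_j\ \text{ whenever } j\ge i+2,\qquad\text{and}\qquad z_i=\gamma_i\ \text{ for all large } i.$$
Let $\mathcal Z_p(\eta)$ be the set of these sequences.

Each $J_p$ is closed under adding $2$ and $3$, and every integer $\ge2$ is a sum of $2$'s and $3$'s. So it is enough to require $z_i>z_{i+2}$ and $z_i>z_{i+3}$. In terms of the *excess* $x_i=z_i-\gamma_i$, these conditions read
$$x_i\ge x_{i+2},\qquad x_i+\chi(i\equiv\eta\bmod2)\ge x_{i+3},\tag{2.6}$$
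where $\chi$ is $1$ for a true statement and $0$ otherwise. In particular, all $x_i$ are nonnegative. The *weight* of $z$ is $|z|=\sum_ix_i$.

We now merge a word $g=(g_1,\dots,g_\ell)$ and a partition $\pi$ into one admissible sequence. Tile $\{1,2,\dots\}$ from left to right by monomers $\{i\}$ and dimers $\{i,i+1\}$ according to the pattern
$$g_\ell\text{ dimers, a monomer, }\ g_{\ell-1}\text{ dimers, a monomer, }\dots,\ g_1\text{ dimers, a monomer, then only dimers.}$$
Number the tiles $1,2,\dots$. If $a=1$, add the tile $\{-1\}$ with number $0$. Let $\tau(i)$ be the number of the tile containing $i$.

Read the elements of $I_a$ tile by tile from left to right, taking the *right* element of each dimer first. If $i$ is the $k$-th element read, put
$$z_i=\pi_k+\lfloor\ell/2\rfloor-\tau(i).\tag{2.7}$$
Set $T(g,\pi)=z$.

**Lemma 2.4.** *The map $T$ is a bijection $\mathcal W\times\mathcal P\to\mathcal Z_{1-2a}(0)\sqcup\mathcal Z_{1-2a}(1)$. The type $\eta$ of $z=T(g,\pi)$ is the parity of $\ell$, and*
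$$\|g\|+4|\pi|=4|z|+(1+2a)\eta.\tag{2.8}$$

*Proof.* Let $\eta$ be the parity of $\ell$, and first take $\pi=\emptyset$. For $i\ge1$, the excess is $\lceil(i+\ell)/2\rceil-\tau(i)$. Suppose that $r$ monomers lie strictly to the right of the tile of $i$. The last element of this tile is then $2\tau(i)-(\ell-r)$. So the excess is $\lceil r/2\rceil$ at the last element of a tile, and $\lfloor r/2\rfloor$ at the first element of a dimer. In particular, it vanishes for large $i$.

Each dimer therefore contributes $r$ to the weight. The monomers together contribute $\sum_{r<\ell}\lceil r/2\rceil=\lfloor\ell^2/4\rfloor$. The index $-1$, if present, contributes $\lfloor\ell/2\rfloor$. For general $\pi$ we get
$$|z|=\lfloor\ell^2/4\rfloor+a\lfloor\ell/2\rfloor+\sum rg_r+|\pi|,$$
which is (2.8).

By (2.7), $z_i>z_j$ if $i<j$ lie in different tiles, while $z_i\le z_{i+1}$ inside a dimer. Hence $z$ is admissible. It determines the tiling, and so it determines $g$ and $\pi$.

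Conversely, let $z\in\mathcal Z_{1-2a}(\eta)$. For $i\ge1$, declare $\{i,i+1\}$ a dimer if $z_i\le z_{i+1}$. Dimers cannot overlap, because $z_i>z_{i+2}$. Far to the right, they are the pairs with $i+\eta$ odd. So the uncovered positive integers, which we take as monomers, are finite in number, and this number $\ell$ has parity $\eta$.

If $i<j$ lie in different tiles, then $z_i>z_j$, either by admissibility or because $j=i+1$ and $\{i,j\}$ is not a dimer. Therefore the numbers $z_i+\tau(i)-\lfloor\ell/2\rfloor$ weakly decrease in the reading order. They are eventually zero by the first paragraph. They form a partition $\pi$ with $T(g,\pi)=z$, where $g$ is the word of the tiling. ∎

## 3 How does the bijection work?

### 3.1 The main step: the operations $\Lambda_p$

Fix $\eta$. For $p\in I_1$, let $p^+$ be the next element of $I_1$. Given $z\in\mathcal Z_p(\eta)$, record the number
$$m=z_p-\max(z_{p+2},z_{p+3})-1.\tag{3.1}$$
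Then delete $z_p$, and *toggle* the entries with indices $i=p+5,p+10,\dots$ by the rule
$$z_i'=\min(z_{i-3},z_{i-2})+\max(z_{i+2},z_{i+3})-z_i.\tag{3.2}$$
All other entries are kept. Write $\Lambda_p(z)=(m,z')$.

**Proposition 3.1.** *The operation $\Lambda_p$ is a bijection $\mathcal Z_p(\eta)\to\mathbb N\times\mathcal Z_{p^+}(\eta)$. Its inverse applies (3.2) again and recovers $z_p$ from (3.1).*

*Proof.* The conditions $z_i>z_{i+2}$ and $z_i>z_{i+3}$ never relate two indices in the same class modulo $5$. Fix the entries outside the class of $p$. The conditions among them are the same in $\mathcal Z_p(\eta)$ and $\mathcal Z_{p^+}(\eta)$.

In both sets, the conditions involving $i=p+5k$ with $k\ge1$ say that
$$\max(z_{i+2},z_{i+3})<z_i<\min(z_{i-3},z_{i-2}),$$
and (3.2) is the reflection of this interval. The conditions involving $p$ say that $m\ge0$.

Finally, for the ground sequence we have $m=0$, and the interval is $(\gamma_i-1,\gamma_i+1)$. So toggling fixes the ground sequence and preserves the condition at infinity. ∎

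Let $p\ge1$. Cut $J_p$ into consecutive *blocks* of five integers, starting with $\{p,\dots,p+4\}$. Call $z\in\mathcal Z_p(\eta)$ *frozen* if, within each block, the excess $x_i$ depends only on the parity of $i$. The *shape* of a frozen sequence is $\nu=(\nu_1,\nu_2,\dots)$, where $\nu_r$ is the sum of the excesses at any two adjacent indices of the $r$-th block.

**Proposition 3.2.** *For $p\ge1$, the shape is a bijection from the frozen sequences in $\mathcal Z_p(\eta)$ onto $\mathcal P$. In the $r$-th block, the frozen sequence $F_p(\nu)$ of shape $\nu$ has excess $\lfloor\nu_r/2\rfloor$ at the indices $i\equiv\eta\pmod2$, and $\lceil\nu_r/2\rceil$ at the others.*

*Proof.* In the $r$-th block, let $\beta_r$ be the excess at the indices $i\equiv\eta\pmod 2$, and $\alpha_r$ the excess at the others. The first condition in (2.6) says that $\alpha$ and $\beta$ weakly decrease. At the first two indices of each block, the second condition says that $\beta_r\le\alpha_r\le\beta_r+1$. Its other instances follow from these by monotonicity. Such pairs $(\alpha,\beta)$ are exactly the upper and lower halves of partitions. ∎

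We can now define the main step. Starting from $z\in\mathcal Z_{1-2a}(\eta)$, apply $\Lambda_p$ for $p\in I_a$ in increasing order, and call the recorded numbers $m_p$. Stop as soon as the current sequence is frozen. (When $a=1$, the operation $\Lambda_{-1}$ is always applied.) Let $\nu$ be the shape reached, set all remaining $m_p$ to zero, and write
$$\Theta(z)=\big((m_p)_{p\in I_a},\nu\big).$$

To describe the weights, define $h_p$ for $p\in\mathbb Z$ by $h_{p+6}=h_p+5$ and the following table.

| $p$ | $-1$ | $0$ | $1$ | $2$ | $3$ | $4$ | $5$ | $6$ |
|---|---|---|---|---|---|---|---|---|
| $h_p$ for $a=0$ | $-1$ | $-1$ | $1$ | $1$ | $2$ | $3$ | $4$ | $4$ |
| $h_p$ for $a=1$ | $1$ | $-1$ | $2$ | $2$ | $3$ | $3$ | $6$ | $4$ |

Split $I_a$ into $I_a'=\{p\in I_a:p\equiv2-a\pmod3\}$ and its complement $I_a''$. Inspecting the least element of $I_a$ in each class modulo $6$ shows that $p\mapsto h_p$ is a bijection

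* from $I_a'$ onto the positive integers congruent to $\pm(1+a)$ modulo $5$;
* from $I_a''$ onto the positive integers not divisible by $5$.

Let $\mathcal M_a$ be the set of finitely supported families $(m_p)_{p\in I_a}$ in $\mathbb N$. The next result is proved in Sections 4.1 and 4.2.

**Theorem 3.3.** *For each $\eta$, the procedure $\Theta$ terminates and is a bijection $\mathcal Z_{1-2a}(\eta)\to\mathcal M_a\times\mathcal P$. Moreover,*
$$|z|=\sum_{p\in I_a}h_pm_p+\begin{cases}(3+a)\operatorname{ev}(\nu)+(2-a)\operatorname{od}(\nu)&\text{if }\eta=0,\\(3+a)\operatorname{od}(\nu)+(2-a)\operatorname{ev}(\nu)&\text{if }\eta=1.\end{cases}\tag{3.3}$$

### 3.2 The two maps

#### 3.2.1 Computing $\Phi:\mathcal D_a\to\mathcal C_a$

Let $\lambda\in\mathcal D_a$. Our running example has $a=0$ and $\lambda=18+15+10+4$, a partition of $47$.

**Step 1.** Compute $(g,\delta)=\operatorname{Br}(\lambda)$.

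In the example, removing the staircase leaves $3,7,10,11$. So $\ell=1$, $v_1=5$ and $u=(1,3,5)$. This gives $g=(2)$ and $\delta=9+6+3+1$.

**Step 2.** Compute $(t,\pi)=S_1(\delta)$. The integer $t$ is kept until Step 5.

Here $\sigma(\{0,2\},\{0\})=(1,\,2+1)$, so $t=1$ and $\pi=3+2+2+1+1$.

**Step 3.** Compute $z=T(g,\pi)$, of type $\eta$. In terms of the excess $x$ of this sequence, the statistic of Theorem 1.3 is
$$b(\lambda)=\sum_{k\ge0}\big(x_{5k+2-a}-x_{5k+4-a}\big).\tag{3.4}$$

Here the tiles are $\{1,2\},\{3,4\},\{5\},\{6,7\},\dots$, and $\eta=1$. The sequence $z$ is the first row of the next table. Its excess is $(2,4,1,3,1,0,0,\dots)$, so $b(\lambda)=1$.

**Step 4.** Compute $((m_p),\nu)=\Theta(z)$.

The example runs as follows, with changed entries in bold.

| $p$ | $z_1$ | $z_2$ | $z_3$ | $z_4$ | $z_5$ | $z_6$ | $z_7$ | $z_8$ | $z_9$ | $z_{10}$ | $z_{11}$ | $z_{12}$ | $m_p$ |
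|---|---|---|---|---|---|---|---|---|---|---|---|---|---|
| 1 | 1 | 2 | −1 | 0 | −2 | −4 | −4 | −5 | −5 | −6 | −6 | −7 | 0 |
| 2 | | 2 | −1 | 0 | −2 | **−2** | −4 | −5 | −5 | −6 | −6 | −7 | 1 |
| 3 | | | −1 | 0 | −2 | −2 | **−3** | −5 | −5 | −6 | −6 | −7 | 0 |
| 4 | | | | 0 | −2 | −2 | −3 | **−3** | −5 | −6 | −6 | −7 | 1 |
| 5 | | | | | −2 | −2 | −3 | −3 | **−4** | −6 | −6 | −7 | |

The last row has excess $(1,2,1,2,1,0,0,\dots)$. It is frozen, with shape $\nu=(3)$.

**Step 5.** Compute $(c,\nu^0,\nu^1)=S_3(\nu)$. Put $s=2c$ if $\eta=0$, and $s=1-2c$ if $\eta=1$. Form two partitions:

* $\mu'$ has $m_p$ parts equal to $4h_p$, for each $p\in I_a'$;
* $\tilde\pi$ has $m_p$ parts equal to $h_p$, for each $p\in I_a''$, together with the parts of $\nu^1$ multiplied by $5$.

Then compute $\tilde\delta=S_1^{-1}(t,\tilde\pi)$.

Here $c=1$, $\nu^0=(1)$, $\nu^1=\emptyset$ and $s=-1$. Further, $\mu'=(4)$, $\tilde\pi=(3)$ and $\tilde\delta=6+1$.

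**Step 6.** Put
$$\tilde\rho=\nu^0\cup\nu^0\cup\{d/5:d\in\tilde\delta,\ 5\mid d\},\qquad\omega=S_2^{-1}(s,\tilde\rho),\qquad\xi=\omega\cup\{2d:d\in\tilde\delta,\ 5\nmid d\}.$$
Then $\xi\in\mathcal G_a$, and we define
$$\Phi(\lambda)=\mu'\cup\operatorname{Gl}(\xi).$$

Here $\tilde\rho=1+1$, $\omega=(29)$ and $\xi=29+12+2$. The outcome is
$$\Phi(18+15+10+4)=29+6+6+4+1+1.$$

#### 3.2.2 Computing $\Psi:\mathcal C_a\to\mathcal D_a$

Let $\mu\in\mathcal C_a$. Each step is numbered after the step of $\Phi$ that it undoes.

**Step 6′.** Let $\mu'$ consist of the parts of $\mu$ divisible by $4$. Apply $\operatorname{Gl}^{-1}$ to the other parts to obtain $\xi$. Let $\omega$ consist of the odd parts of $\xi$, and compute $(s,\tilde\rho)=S_2(\omega)$. Write $\tilde\rho=\nu^0\cup\nu^0\cup\varepsilon$ as in (2.1). Let $\tilde\delta$ consist of the halves of the even parts of $\xi$, together with the parts of $\varepsilon$ multiplied by $5$.

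**Step 5′.** Compute $(t,\tilde\pi)=S_1(\tilde\delta)$. Read the numbers $m_p$ and the partition $\nu^1$ from $\mu'$ and $\tilde\pi$. Let $\eta$ be the parity of $s$. Put $c=s/2$ if $s$ is even, and $c=(1-s)/2$ otherwise. Compute $\nu=S_3^{-1}(c,\nu^0,\nu^1)$.

**Step 4′.** Let $P\ge1$ be minimal with $m_p=0$ for all $p\ge P$. Start from the frozen sequence $F_P(\nu)$ of type $\eta$. Apply $\Lambda_p^{-1}(m_p,\cdot)$ for the elements $p<P$ of $I_a$ in decreasing order, and call the result $z$.

**Steps 3′, 2′, 1′.** Compute $(g,\pi)=T^{-1}(z)$, then $\delta=S_1^{-1}(t,\pi)$, and set $\Psi(\mu)=\operatorname{Br}^{-1}(g,\delta)$.

## 4 Proof that $\Phi$ and $\Psi$ are inverse bijections

### 4.1 Termination and bijectivity of $\Theta$

For $z\in\mathcal Z_p(\eta)$ and $j\in J_p$, put
$$X_j=\sum_{k\ge0}x_{j+5k},\qquad f_j=X_j-X_{j+2}=\sum_{k\ge0}(x_{j+5k}-x_{j+2+5k}).$$
By (2.6), every term in these sums is nonnegative. When $\Lambda_p(z)=(m,z')$, primes mark the quantities attached to $z'$. Clearly $X_j'=X_j$ unless $j\equiv p\pmod5$.

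**Lemma 4.1.** *For every $p\in I_1$,*
$$X_p+X'_{p+5}=m+X_{p+2}+X_{p+3}.\tag{4.1}$$

*Proof.* Let $L_k$ and $M_k$ be the minimum and maximum of $z_{p+2+5k}$ and $z_{p+3+5k}$. Then $z_p=m+1+M_0$, and $z_{p+5k}+z'_{p+5k}=L_{k-1}+M_k$ for $k\ge1$. Adding these equations gives
$$\sum_{k=0}^Kz_{p+5k}+\sum_{k=1}^Kz'_{p+5k}=m+1+\sum_{k=0}^{K-1}(z_{p+2+5k}+z_{p+3+5k})+M_K.$$
The ground sequence satisfies the same equation with $m=0$. For large $K$, it also has the same $M_K$. The difference of the two equations is (4.1). ∎

For $p\ge1$ and $z\in\mathcal Z_p(\eta)$, define the nonnegative integers
$$\Delta=f_p+f_{p+1}+f_{p+2},\qquad U=X_{p+1}+2X_{p+2}+2X_{p+3}+X_{p+4}.$$
The sequence $z$ is frozen if and only if $\Delta=0$. For $z'$, the quantities $\Delta'$ and $U'$ are defined with $p+1$ in place of $p$.

**Lemma 4.2.** *For $p\ge1$,*
$$(f'_{p+1},f'_{p+2},f'_{p+3})=(f_{p+1},f_{p+2},f_p-m),\qquad\Delta'=\Delta-m,\qquad U'=U-\Delta'.\tag{4.2}$$
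*Moreover, $\Lambda_p(F_p(\nu))=(0,F_{p+1}(\nu))$ for every partition $\nu$.*

*Proof.* The numbers $f_{p+1}$ and $f_{p+2}$ do not involve the class of $p$. By (4.1),
$$f'_{p+3}=X_{p+3}-X'_{p+5}=X_p-X_{p+2}-m.$$
This proves the first two formulas. For the third, both $U-U'$ and $\Delta'$ equal $X_{p+1}+X_{p+2}-X_{p+4}-X'_{p+5}$.

If $z$ is frozen, then $0\le\Delta'=-m$. So $m=0$ and $z'$ is frozen. The indices $p+1+5k$ and $p+2+5k$ lie in block number $k+1$ for both $z$ and $z'$, and their entries are not toggled. Hence the two shapes agree. ∎

Now let $z\in\mathcal Z_{1-2a}(\eta)$, and apply all the operations $\Lambda_p$, $p\in I_a$, without stopping. Write $z^{(p)}\in\mathcal Z_p(\eta)$ for the successive sequences.

By (4.2), from $p=1$ on, $U$ strictly decreases at each operation whose result is not frozen. Since $U\ge0$, a frozen sequence is reached, so $\Theta$ terminates. By Lemma 4.2, all later operations record $0$ and preserve the shape. Continuing past the stopping point therefore does not change $\Theta(z)=((m_p),\nu)$. We also obtain
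$$\Delta(z^{(P)})=\sum_{p\ge P}m_p\qquad(P\ge1).\tag{4.3}$$

Let $((m_p),\nu)\in\mathcal M_a\times\mathcal P$ be given, and choose $P\ge1$ beyond the support of $(m_p)$. By (4.3) and Lemma 4.2, the equality $\Theta(z)=((m_p),\nu)$ holds exactly when the operations with $p<P$ record the given numbers and $z^{(P)}=F_P(\nu)$. By Proposition 3.1, exactly one $z$ has this property. So $\Theta$ is a bijection, and Step 4′ computes its inverse.

### 4.2 The weight formula

We prove (3.3). For both values of $a$,
$$h_j+h_{j+5}=h_{j+2}+h_{j+3}\qquad(j\in\mathbb Z).\tag{4.4}$$
It suffices to check $j=1,\dots,6$. Both sides then equal $5,7,8,10,12,13$ when $a=0$, and $6,9,10,11,14,15$ when $a=1$.

For $p\ge1$ and $z\in\mathcal Z_p(\eta)$, put
$$W_p(z)=h_pX_p+h_{p+1}X_{p+1}+(h_{p+2}-h_p)X_{p+2}-h_{p-2}X_{p+3}-h_{p-1}X_{p+4}.$$

**Lemma 4.3.** *If $p\ge1$ and $\Lambda_p(z)=(m,z')$, then $W_p(z)=h_pm+W_{p+1}(z')$.*

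*Proof.* We have
$$W_{p+1}(z')=h_{p+1}X_{p+1}+h_{p+2}X_{p+2}+(h_{p+3}-h_{p+1})X_{p+3}-h_{p-1}X_{p+4}-h_pX'_{p+5}.$$
Substitute $X'_{p+5}=m+X_{p+2}+X_{p+3}-X_p$. The coefficient of $X_{p+3}$ becomes $h_{p+3}-h_{p+1}-h_p$, which equals $-h_{p-2}$ by (4.4). The result is $W_p(z)-h_pm$. ∎

From the table of the $h_p$,
$$W_1=\begin{cases}X_1+X_2+X_3+X_4+X_5&\text{if }a=0,\\2X_1+2X_2+X_3-X_4+X_5&\text{if }a=1.\end{cases}\tag{4.5}$$
If $a=0$, then $|z|=W_1(z)$. If $a=1$, then $|z|=X_{-1}+X_1+X_2+X_3+X_5$, and (4.1) gives $X_{-1}=m_{-1}+X_1+X_2-X_4'$. In that case $|z|=h_{-1}m_{-1}+W_1(z^{(1)})$.

In both cases, Lemma 4.3 gives, for large $P$,
$$|z|=\sum_{p\in I_a}h_pm_p+W_P(F_P(\nu))=\sum_{p\in I_a}h_pm_p+W_1(F_1(\nu)).$$
The second equality comes from applying Lemmas 4.2 and 4.3 to $F_1(\nu),\dots,F_{P-1}(\nu)$.

For $F_1(\nu)$ we have $X_1=X_3=X_5$, $X_2=X_4$ and $X_1+X_2=|\nu|$. So (4.5) gives
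$$W_1(F_1(\nu))=(3+a)X_1+(2-a)X_2.$$
The first index of the $r$-th block is $5r-4$, which has the parity of $r$. By Proposition 3.2, its excess is $\lfloor\nu_r/2\rfloor$ if $r\equiv\eta\pmod2$, and $\lceil\nu_r/2\rceil$ otherwise. This is the number of even cells in row $r$ of $\nu$ when $\eta=0$, and the number of odd cells when $\eta=1$. Hence $X_1$ equals $\operatorname{ev}(\nu)$ or $\operatorname{od}(\nu)$ respectively. This proves (3.3) and completes the proof of Theorem 3.3. ∎

### 4.3 Proof of Theorem 1.2

**Bijectivity.** The six steps transform the data as follows:
$$\lambda\ \mapsto\ (g,\delta)\ \mapsto\ (t,g,\pi)\ \mapsto\ (t,z)\ \mapsto\ (t,\eta,(m_p),\nu)\ \mapsto\ (\mu',\tilde\delta,s,\nu^0)\ \mapsto\ \Phi(\lambda).$$
Steps 1 to 4 are bijections by Lemma 2.2, Section 2.1, Lemma 2.4 and Theorem 3.3. Together they map $\mathcal D_a$ onto $\mathbb Z\times\{0,1\}\times\mathcal M_a\times\mathcal P$.

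In Step 5, the maps $S_3$ and $S_1^{-1}$ are bijections, and so is $(\eta,c)\mapsto s$ from $\{0,1\}\times\mathbb Z$ to $\mathbb Z$. By the two properties of $p\mapsto h_p$ in Section 3.1, the map $((m_p),\nu^1)\mapsto(\mu',\tilde\pi)$ is also a bijection. Here $\tilde\pi$ ranges over $\mathcal P$, and $\mu'$ ranges over the partitions in $\mathcal C_a$ with all parts divisible by $4$.

In Step 6, the pair formed by $\nu^0$ and the multiples of $5$ in $\tilde\delta$ corresponds bijectively to $\tilde\rho\in\mathcal P$, by (2.1). Then $(s,\tilde\rho)$ corresponds to the odd parts of $\xi$, and the rest of $\tilde\delta$ corresponds to its even parts. So $(\tilde\delta,s,\nu^0)\mapsto\xi$ is a bijection $\mathcal Q\times\mathbb Z\times\mathcal P\to\mathcal G_a$. By Lemma 2.3, $\operatorname{Gl}(\xi)$ runs bijectively over the partitions in $\mathcal C_a$ with no part divisible by $4$.

Thus $\Phi$ is a bijection onto $\mathcal C_a$, and $\Psi$ inverts it step by step.

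**Size.** Lemma 2.2, (2.3) and (2.8) give
$$|\lambda|=2(2t^2-t)+4|z|+(1+2a)\eta.$$
By (2.5), the last term of (3.3) equals $5\operatorname{ev}(\nu)-(2-a)c$ if $\eta=0$, and $5\operatorname{ev}(\nu)-(3+a)c$ if $\eta=1$. On the other hand,
$$5s^2-(4-2a)s=\begin{cases}20c^2-4(2-a)c&\text{if }s=2c,\\20c^2-4(3+a)c+1+2a&\text{if }s=1-2c.\end{cases}$$
Using (2.5) again, we find for both types that
$$4|z|+(1+2a)\eta=4\sum_ph_pm_p+20|\nu^1|+20|\nu^0|+5s^2-(4-2a)s.$$
The first two terms on the right add up to $|\mu'|+4|\tilde\pi|$. By (2.3) and (2.4),
$$
\begin{aligned}
|\lambda|&=|\mu'|+2|\tilde\delta|+20|\nu^0|+5s^2-(4-2a)s\\
&=|\mu'|+\sum_{d\in\tilde\delta,\ 5\nmid d}2d+10|\tilde\rho|+5s^2-(4-2a)s\\
&=|\mu'|+|\xi|=|\Phi(\lambda)|.
\end{aligned}
$$

**Cost.** Let $n=|\lambda|\geq 1$. We store an admissible sequence up to its last nonzero excess. After Step 3 we have $|z|\le n/4$, so by (2.6) the excess vanishes beyond an index $O(n)$.

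By (4.3), Step 4 stops just after the last nonzero $m_p$, or at $z^{(1)}$ if there is none with $p\ge1$. By (3.3), $m_p\ne0$ implies $h_p\le n/4$. So Step 4 applies $O(n)$ operations $\Lambda_p$. Each extends the support of the excess by at most three places, and therefore involves $O(n)$ toggles. A toggled entry lies between two existing entries, so all stored entries remain $O(n)$ in absolute value.

Every other step sorts or scans $O(n)$ integers of size $O(n)$. The total cost is $O(n^2)$. The map $\Psi$ passes through the same objects in reverse order, at the same cost. ∎

### 4.4 Proof of Theorem 1.3

The statistic (3.4) is $f_{2-a}$ for the sequence $z$ of Step 3. It has the same value on $z^{(1)}$: for $a=0$ the two sequences coincide, and for $a=1$ the operation $\Lambda_{-1}$ changes neither $X_1$ nor $X_3$.

For each $p\ge1$, exactly one of the three numbers $f_p,f_{p+1},f_{p+2}$ attached to $z^{(p)}$ has index congruent to $2-a$ modulo $3$. By the first formula in (4.2), the operation $\Lambda_p$ lowers this number by $m_p$ if $p\in I_a'$, and leaves it unchanged otherwise. It is zero once the sequence is frozen. Hence
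$$b(\lambda)=\sum_{p\in I_a'}m_p.$$
This is the number of parts of $\mu'$, that is, the number of parts of $\Phi(\lambda)$ divisible by $4$. The theorem now follows from Theorem 1.2. ∎

**Remark 4.4.** The passage from base $q$ to tilings in base $q^4$ is specific to modulus $5$. We do not know a direct bijection for Gordon's generalization to all odd moduli [1, Chapter 7].

## References

[1] G. E. Andrews, *The Theory of Partitions*, Cambridge University Press, 1998.

[2] A. Borodin, *Periodic Schur process and cylindric partitions*, Duke Math. J. **140** (2007), 391–468.

[3] C. Boulet and I. Pak, *A combinatorial proof of the Rogers–Ramanujan and Schur identities*, J. Combin. Theory Ser. A **113** (2006), 1019–1030.

[4] D. M. Bressoud, *A new family of partition identities*, Pacific J. Math. **77** (1978), 71–74.

[5] D. M. Bressoud, *A combinatorial proof of Schur's 1926 partition theorem*, Proc. Amer. Math. Soc. **79** (1980), 338–340.

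[6] D. M. Bressoud and D. Zeilberger, *A short Rogers–Ramanujan bijection*, Discrete Math. **38** (1982), 313–315.

[7] W. H. Burge, *Restricted partition pairs*, J. Combin. Theory Ser. A **63** (1993), 210–222.

[8] S. Corteel, *Rogers–Ramanujan identities and the Robinson–Schensted–Knuth correspondence*, Proc. Amer. Math. Soc. **145** (2017), 2011–2022.

[9] O. Foda and T. A. Welsh, *Cylindric partitions, $W_r$ characters and the Andrews–Gordon–Bressoud identities*, J. Phys. A **49** (2016), 164004.

[10] M. Fukuda, S. Nakamura, Y. Matsuo and R.-D. Zhu, *SH$^c$ realization of minimal model CFT: triality, poset and Burge condition*, arXiv:1509.01000.

[11] A. M. Garsia and S. C. Milne, *A Rogers–Ramanujan bijection*, J. Combin. Theory Ser. A **31** (1981), 289–339.

[12] C. Godar and B. Young, *Bijectivizing the PT–DT correspondence*, arXiv:2411.09920.

[13] J. Guo, H. Shen, J. Liu and L. Zhi, *A solution to Iima–Yoshino Problem 2.3*, arXiv:2609.06477.

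[14] I. Konan, *A bijective proof and generalization of Siladić's theorem*, arXiv:1906.00089.

[15] R. Langer, *Enumeration of cylindric plane partitions, part II*, arXiv:1209.1807.

[16] I. Pak, *Hook length formula and geometric combinatorics*, Sém. Lothar. Combin. **46** (2001), Art. B46f.

[17] I. Pak, *Partition bijections, a survey*, Ramanujan J. **12** (2006), 5–75.

[18] I. Siladić, *Twisted $\mathfrak{sl}(3,\mathbb C)^\sim$-modules and combinatorial identities*, Glas. Mat. Ser. III **52** (2017), 53–77.

[19] L. J. Rogers, *Second memoir on the expansion of certain infinite products*, Proc. London Math. Soc. **25** (1894), 318–343.

[20] L. J. Rogers and S. Ramanujan, *Proof of certain identities in combinatory analysis*, Proc. Cambridge Philos. Soc. **19** (1919), 211–216.

[21] D. Stanton, *The Rogers–Ramanujan identities and Cauchy's identity*, SIGMA **21** (2025), 049.

[22] D. Stanton, *Partial sums of Rogers–Ramanujan functions*, arXiv:2611.26719.
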